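\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Qb{\overline{\mathbb{Q}}}
\newcommand\Cx{\mathbb{C}}
\renewcommand\H{\mathrm{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cX{\mathcal{X}}
\newcommand\cC{\mathcal{C}}
\newcommand\CH{\mathrm{CH}}
\newcommand\Pic{\mathrm{Pic}}
\newcommand\Der{\mathrm{Der}}
\newcommand\End{\mathrm{End}}
\newcommand\AJ{\mathrm{AJ}}
\newcommand\dv{\operatorname{div}}
\newcommand\ten{\otimes}

\begin{document}

\title{Semiregular representatives for cycles on Calabi--Yau threefolds}
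\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every one-cycle on a threefold with trivial canonical bundle over $\Qb$ becomes rationally equivalent, once linear sections are added, to a semiregular nodal curve immersed in the threefold. Over $\Cx$, the same holds modulo algebraic equivalence. This solves Bloch's problem on semiregular representatives for these threefolds, with unramified maps in place of subschemes.

It follows that a cycle extends along a projective deformation whenever its cohomology class stays Hodge, with no multiple taken, so that specialisation of Griffiths groups is always surjective. We also show that every class in $\CH^2(X,1)$, for a K3 or abelian surface $X$ over $\Qb$, extends along every projective deformation of $X$.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Blo}, Bloch proved that a semiregular subscheme of a smooth projective variety follows any deformation along which its cohomology class stays Hodge. He raised the problem of finding semiregular representatives for cycle classes of codimension greater than one, where we may multiply the class by an integer and add linear sections. The criterion was extended to sheaves by Buchweitz and Flenner \cite{BF}. Representatives have had to be found one geometric situation at a time, as in \cite{DK,Mar}. Lifting classes to infinitesimal neighbourhoods is better understood \cite{BEK,Mor}, but a formal lift need not be algebraic.

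The first case of Bloch's problem concerns curves on threefolds. When the canonical bundle is trivial, Voisin \cite{Voi2} and Totaro \cite{Tot} proved the integral Hodge conjecture, which tells us which \emph{cohomology classes} of curves survive a deformation. Much more information is carried by the Chow and Griffiths groups. Clemens \cite{Cle} and Voisin \cite{Voi1} constructed infinitely many independent homologically trivial cycles which deform, and Kley \cite{Kle} and Knutsen \cite{Knu} constructed rigid curves on general complete intersections. Those results produce particular cycles. They leave open whether a \emph{given} cycle on a special threefold has a representative which deforms.

In this paper, we construct such representatives for all cycles (Theorem \ref{repthm}):

\begin{theorem*}
Take a smooth projective threefold $X$ over $\Qb$ with trivial canonical bundle, a very ample line bundle $H$, and $z\in \CH_1(X)$. Then there are a nodal curve $D$, a semiregular unramified morphism $\phi\colon D\to X$ and an integer $m$ with
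\[
\phi_*[D]=z+mH^2\in \CH_1(X).
\]
If $\H^1(X,\cO_X)=0$, then $\H^0(D,N_\phi)=\H^1(D,N_\phi)=0$. For $X$ and $z$ over $\Cx$, the same holds modulo algebraic equivalence.
\end{theorem*}

Our morphism $\phi$ is not an embedding, and we do not know whether it can be chosen to be one. This makes no difference for deformations (Corollary \ref{defcor}):

\begin{theorem*}
Take a smooth projective morphism $\cX\to S$ of smooth complex varieties, whose fibre $X$ at $s$ is a threefold with trivial canonical bundle. Take $z\in\CH_1(X)$ whose cohomology class stays Hodge near $s$. Then there are an \'etale neighbourhood $S'$ of $s$ and a class in $\CH^2(\cX_{S'})$ whose restriction to $X$ is algebraically equivalent to $z$. If $X$ and $z$ are defined over $\Qb$, the restriction can be taken to equal $z$.
\end{theorem*}

Thus every element of the Griffiths group of $X$ is a specialisation from the geometric generic fibre. The last assertion of the theorem fails for cycles over $\Cx$, and the whole theorem fails for threefolds of general type (Remark \ref{sharprk}).

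There is a parallel statement for higher Chow cycles on surfaces. Chen and Lewis \cite{CL} deformed certain such cycles away from special K3 surfaces in order to prove the Hodge-$\mathcal D$ conjecture for general ones, and further families are constructed in \cite{Sre}. We show that over $\Qb$ every class deforms (Corollary \ref{k1cor}):

\begin{theorem*}
Take a K3 or abelian surface $X$ over $\Qb$, and a smooth projective morphism $\cX\to S$ of smooth complex varieties with fibre $X_{\Cx}$ at $s$. Then every class in $\CH^2(X,1)$ extends to $\CH^2(\cX_{S'},1)$ for some \'etale neighbourhood $S'$ of $s$.
\end{theorem*}

The proofs rest on the duality between deformations and obstructions given by the volume form. A condition that two curves should meet removes one deformation, and joining the curves at that point then removes one obstruction. Attaching curves in order to improve a normal bundle is a familiar device \cite{HH,GHS}. The difficulty here is that each curve we attach brings obstructions of its own. We therefore need a finite configuration of linear sections which contains any prescribed ones and is held rigid by its own incidences.

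Such configurations are built in \S\ref{configsn}, using von Staudt's idea of encoding arithmetic by incidences (see \cite{Vak} for its use in deformation theory). Incidences inside pencils force a first-order deformation to be the sum of a linear map and a derivation of the ground field. Incidences at points of $X$ then force that derivation to lift to $X$, and over a suitable field of definition it must vanish. In \S\ref{threesn} we assemble a nodal curve from the configuration, using \'etale covers to separate the nodes. In \S\ref{surfsn} we use the same configurations on a surface, where each triple point contributes a term of rank one to the derivative of an Abel--Jacobi map.

\tableofcontents

\subsection*{Notation and conventions}

Throughout, $k$ is an algebraically closed subfield of $\Cx$, and $X$ is a smooth connected projective $k$-variety of dimension $n\in\{2,3\}$ with $K_X\cong\cO_X$. Chow groups have integer coefficients.

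We fix a very ample line bundle $H$ and set $V:=\H^0(X,H)$. A \emph{form} is a non-zero section of a positive power of $H$. We write $X_a$ for the zero scheme of a form $a$, and call $a$ smooth or reduced if $X_a$ is so. Forms $a_1,\dots,a_r$ are \emph{transversal} if their common zero scheme is smooth of codimension $r$.

We use Bertini's theorem freely, including the version for hypersurfaces through a smooth curve in a threefold or a finite curvilinear scheme \cite{AK}. We also use Kodaira vanishing without comment. By hard Lefschetz and the isomorphism $T_X\cong\Omega^{n-1}_X$, contraction with $c_1(H)$ gives an isomorphism
\begin{equation}\label{HL}
\H^0(X,T_X)\to \H^1(X,\cO_X).
\end{equation}

\section{Rigid configurations of hyperplane sections}\label{configsn}

\subsection{Fields of definition}

\begin{definition}
Say that $k$ is \emph{minimal} for $X$ if no non-zero derivation of $k$ lifts to a derivation of $\cO_X$.
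\end{definition}

Equivalently, the Kodaira--Spencer map $\Der(k)\to\H^1(X,T_X)$ is injective. In particular, $\Der(k)$ is then finite-dimensional. The field $\Qb$ is always minimal.

\begin{lemma}\label{minlemma}
Every smooth projective complex variety has a model over an algebraically closed subfield which is minimal for it.
\end{lemma}
\begin{proof}
Choose an algebraically closed field of definition $k$ of least transcendence degree. By Buium's theorem \cite{Bui}, a smooth projective variety over $k$ descends to the field of constants of those derivations of $k$ which lift to it. That field is algebraically closed, so it equals $k$.
\end{proof}

For the rest of this section, we assume that $k$ is minimal for $X$.

\subsection{Coherent deformations}

For smooth $s\in V$, the differential $ds$ identifies the normal bundle of $X_s$ with $H|_{X_s}$.

\begin{definition}
A \emph{star} at $x\in X(k)$ is a tuple $s_0,\dots,s_n\in V$ vanishing at $x$, such that every subfamily with at most $n$ members is transversal.
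\end{definition}

A general tuple vanishing at $x$ is a star.

\begin{definition}
Given a finite set $F\subset V$ of smooth forms, a \emph{deformation} of $F$ is a collection of sections $\delta(s)\in\H^0(X_s,H)$ for $s\in F$, with $\delta(cs)=c\delta(s)$ whenever $c\in k$ and $s,cs\in F$. It is \emph{coherent} if it satisfies the following conditions.
\begin{itemize}
\item[(P)] If $a,b,a+b\in F$, with $a,b$ transversal, then $\delta(a+b)=\delta(a)+\delta(b)$ on $X_a\cap X_b$.
\item[(S)] If $s_0,\dots,s_n\in F$ form a star at $x$, then there is $v\in T_xX$ with $\delta(s_i)(x)=ds_i(v)$ for all $i$.
\end{itemize}
\end{definition}

We always enlarge $F$ so that $F=-F$. A vector field $v$ on $X$ gives a coherent deformation $s\mapsto ds(v)$. For $t\in V$, we write $\delta(s)\equiv t$ to mean that $\delta(s)=t|_{X_s}$; this determines $t$ modulo $ks$.

\begin{lemma}\label{pencil}
Take a deformation $\delta$ satisfying \textup{(P)}, and $a,b,c=a+b\in F$ with $a,b$ transversal.
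\begin{enumerate}
\item Let $\xi(s)\in\H^1(X,\cO_X)$ be the obstruction to lifting $\delta(s)$ to $V$. Then $\xi(a)=\xi(b)=\xi(c)$.
\item Suppose that also $c=a'+b'$ for transversal $a',b'\in F$ with $\langle a',b'\rangle\ne\langle a,b\rangle$. Suppose that $\delta(s)\equiv t_s$ for $s=a,b,a',b'$, with $t_a+t_b=t_{a'}+t_{b'}$. Then $\delta(c)\equiv t_a+t_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $Y=X_a\cap X_b$. The Koszul resolution shows that $\H^0(I_Y\ten H)=\langle a,b\rangle$, and that $\H^1(\cO_X)\ten\langle a,b\rangle$ injects into $\H^1(I_Y\ten H)$. The connecting map sends $\delta(s)|_Y$ to $\xi(s)\ten s$. Thus (P) gives $\xi(c)\ten(a+b)=\xi(a)\ten a+\xi(b)\ten b$, proving (1).

In (2), we can therefore lift $\delta(c)$ to some $t\in V$. Then $t-t_a-t_b$ lies in $\langle a,b\rangle\cap\langle a',b'\rangle=kc$.
\end{proof}

\subsection{Von Staudt's construction}

\begin{lemma}\label{additive}
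Take a finitely generated subgroup $\Gamma\subset V$ which spans $V$ over $k$, and a finite set $F_0\subset\Gamma$ of smooth forms. Then there is a finite set $F$ of smooth forms, with $F_0\subset F\subset\Gamma$, having the following property. For any deformation $\delta$ of $F$ satisfying \textup{(P)}, after subtracting a vector field there is an additive map $\ell\colon\Gamma\to V$ with $\delta(w)\equiv\ell(w)$ for all $w\in F$.
\end{lemma}
\begin{proof}
Choose $s_0\in\Gamma$ and a basis $d_1,\dots,d_r\in\Gamma$ of $\Gamma\ten\Q$. Put $d_0=0$ and $R=\{d_i-d_j: i\ne j\}$. Since $\Gamma$ is Zariski dense in $V$, a general choice makes the members of $R$ smooth and the pairs $d_i,d_j$ transversal for $1\le i<j$. It also gives the following property for $s=s_0$:
\begin{itemize}
\item[$(*)$] $s$ is smooth, $s,v$ are transversal for all $v\in R$, and $s,v,v'$ are linearly independent for all $v,v'\in R$ with $v'\neq\pm v$.
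\end{itemize}

We first arrange that $(*)$ holds on the whole of $\Lambda:=s_0+\sum\Z d_i$. The condition is open, so it is implied by $P(s)\neq0$ for some polynomial $P$ with $P(s_0)\ne0$. Apply a suitable $\Q$-linear map $k\to\Q$ to the coefficients of $P(s_0+\sum n_id_i)$. This gives an integral polynomial in the $n_i$ with non-zero constant term. It now suffices to multiply all the $d_i$ by a prime not dividing that term.

We describe a sequence of deductions, and let $F$ consist of the forms which they use. Every form will be linked to $s_0$ by triples as in Lemma \ref{pencil}, so $\xi$ will be constant on $F$. By \eqref{HL}, we may subtract a vector field and assume that $\xi=0$.

Choose $\sigma\in V$ with $\delta(s_0)\equiv\sigma$. By (P), we can choose lifts $\ell(d_i)$ of the $\delta(d_i)$ with $\delta(s_0+d_i)\equiv\sigma+\ell(d_i)$. Extend $\ell$ to $\Gamma$ by $\Q$-linearity. Applying Lemma \ref{pencil}(2) to the identity $d_i-d_j=(s_0+d_i)-(s_0+d_j)$ gives $\delta(v)\equiv\ell(v)$ for all $v\in R$.

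Call $s\in\Lambda$ \emph{known} once we have shown that $\delta(s)\equiv\sigma+\ell(s-s_0)$. By Lemma \ref{pencil}(2) and $(*)$, if $s-v$ and $s-v'$ are known for some $v,v'\in R$ with $v'\ne\pm v$, then $s$ becomes known. Suppose that $s+d_0,\dots,s+d_r$ are known, as they are for $s=s_0$, and put $s'=s+d_a-d_b$ with $a\ne b$. Then:
\begin{itemize}
\item $s'+d_b=s+d_a$ is known;
\item for $i\neq a,b$, we obtain $s'+d_i$ from $s+d_a$ and $s+d_i$;
\item we obtain $s'+d_a$ from $s'+d_b$ and one such $s'+d_i$.
\end{itemize}
Hence any element of $\Lambda$ becomes known after finitely many steps.

Now take $w\in F_0\cup\{s_0,s_0+d_1\}$, and $m>0$ with $mw\in\sum\Z d_i$. Since $w$ is smooth, we can find $s,s'\in\Lambda$, each transversal to $w$, with $s,s',w$ independent. Make $s,s',s+mw,s'+mw$ known. Lemma \ref{pencil}(2), applied to
\[
mw=(s+mw)-s=(s'+mw)-s',
\]
then gives $\delta(w)\equiv\ell(w)$. The cases $w=s_0$ and $w=s_0+d_1$ show that $\sigma-\ell(s_0)$ lies in $ks_0\cap k(s_0+d_1)=0$. Thus $\delta\equiv\ell$ on all the forms used.
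\end{proof}

Fix a basis $e_0,\dots,e_N$ of $V$, and let derivations of $k$ act on $V$ through coordinates.

\begin{lemma}\label{stars}
There are finitely many stars with the following property. If $A\in\End_k(V)$ and $\partial\in\Der(k)$ are such that $\delta(s):=(As+\partial s)|_{X_s}$ satisfies \textup{(S)} for these stars, then $\partial=0$ and $A$ is a scalar.
\end{lemma}
\begin{proof}
Each star imposes a linear condition on the finite-dimensional space of pairs $(A,\partial)$. We may therefore assume that (S) holds for all stars.

Put $\ell=A+\partial$, so that $\ell(cs)=c\ell(s)+\partial(c)s$. The map $s\mapsto\ell(s)(x)$ is thus $k$-linear on the sections vanishing at $x$. Condition (S) says that it kills the combination of $s_0,\dots,s_n$ which vanishes to second order at $x$. Since general tuples are stars, it kills every section vanishing to second order at $x$.

Extend $\ell$ to a derivation of $\mathrm{Sym}\,V$ lying over $\partial$. Take a homogeneous $f$ of degree $d$ in the ideal of $X$, and $x\in X(k)$. Choose a basis $y_0,\dots,y_N$ of $V$ with $y_i(x)=0$ for $i>0$. Then $f\equiv y_0^{d-1}s$ modulo $(y_1,\dots,y_N)^2$, for some $s\in V$ vanishing to second order at $x$ on $X$. Hence $\ell(f)(x)=0$.

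It follows that $\ell$ preserves the ideal of $X$. So $\partial$ lifts to $\cO_X$, and is zero by minimality. Now $A$ induces a vector field on $X$ which lifts to $H$, and this field vanishes by \eqref{HL}. Every point of $X$ is thus an eigenvector of the transpose of $A$. As $X$ is irreducible and spans the ambient space, $A$ is a scalar.
\end{proof}

\begin{proposition}\label{rigid}
Every finite set $F_0\subset V$ of smooth forms lies in a finite set $F\subset V$ of smooth forms all of whose coherent deformations come from vector fields on $X$.
\end{proposition}
\begin{proof}
Enlarge $F_0$ to contain the stars of Lemma \ref{stars}, and let $b_1,\dots,b_r$ be the non-zero coordinates of its members. Choose $d\ge1$ such that the ideal of relations between the $b_i$ over $\Q$ is generated in degrees at most $d$. Let $\Gamma_j$ be the group generated by the vectors $q(b)e_i$, for $q$ an integral polynomial of degree at most $j$.

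Choose a finite set $G\subset\Gamma_{d-1}$ of smooth forms on which no non-zero $k$-valued quadratic polynomial on the lattice $\Gamma_{d-1}$ vanishes identically. Let $F$ be given by Lemma \ref{additive} for the group $\Gamma_d$ and the set $F_0\cup G\cup\bigcup_i b_iG$.

Take a coherent deformation $\delta$ of $F$. We may assume that $\delta\equiv\ell$ with $\ell$ additive. For $w\in G$, the equation $\delta(b_iw)=b_i\delta(w)$ gives
\[
w\wedge\bigl(\ell(b_iw)-b_i\ell(w)\bigr)=0.
\]
This is quadratic in $w$, so it holds on all of $\Gamma_{d-1}$. Comparing $w$, $w'$ and $w+w'$ for independent $w,w'$, we find constants $D_i\in k$ with $\ell(b_iw)=b_i\ell(w)+D_iw$ on $\Gamma_{d-1}$. By induction on degree,
\[
\ell(q(b)e_j)=q(b)\ell(e_j)+\sum_i\frac{\partial q}{\partial b_i}(b)\,D_i\,e_j\qquad(\deg q\le d).
\]
Applying this to the relations shows that $b_i\mapsto D_i$ defines a derivation $\Q[b]\to k$, which we extend to $\partial\in\Der(k)$. Then $\ell=A+\partial$ on $\Gamma_d$, where $Ae_j=\ell(e_j)$. By Lemma \ref{stars}, $\ell$ is a scalar, so $\delta=0$.
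\end{proof}

\section{Semiregularity for curves on threefolds}\label{threesn}

In this section $n=3$, and $\Omega$ denotes a volume form on $X$.

\subsection{Nodal curves}

An unramified morphism $\phi\colon D\to X$ from a proper nodal curve, not necessarily connected, has a locally free normal sheaf $N_\phi$ of rank two. Adjunction gives $N_\phi\ten\phi^*K_X\cong N_\phi^\vee\ten\omega_D$.

\begin{definition}
Say that $\phi$ is \emph{semiregular} if the map
\[
\H^0(X,\Omega^2_X)=\H^0(X,T_X\ten K_X)\to\H^0(D,N_\phi^\vee\ten\omega_D)
\]
is surjective.
\end{definition}

For an embedding, the dual map $\H^1(D,N_\phi)\to\H^3(X,\Omega^1_X)$ is Bloch's semiregularity map. Since $K_X$ is trivial, semiregularity just says that every section of $N_\phi$ comes from a vector field on $X$.

\begin{definition}
Take smooth curves $C,C'$ with unramified maps to $X$. A \emph{crossing} is a pair of points $p\in C$, $p'\in C'$ with the same image $x$ and distinct tangent lines. Choose a linear form $\lambda$ on $T_xX$ whose kernel is spanned by these lines. The \emph{incidence form} of the crossing is
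\[
\mu(\nu,\nu'):=\lambda(\nu(p))-\lambda(\nu'(p')),\qquad \nu\in\H^0(C,N_C),\ \nu'\in\H^0(C',N_{C'}).
\]
\end{definition}

Note that $\mu(\nu,\nu')=0$ precisely when $\nu(p)$ and $\nu'(p')$ come from a single vector in $T_xX$.

\begin{lemma}\label{nodal}
Suppose that $\phi\colon D\to X$ is obtained by gluing smooth proper curves $C_i$ along crossings, with no point of $\coprod C_i$ used twice. If the incidence forms are linearly independent on $T:=\bigoplus\H^0(C_i,N_{C_i})$, then $\H^0(D,N_\phi)$ is their common kernel.
\end{lemma}
\begin{proof}
At a node, choose formal coordinates $x,y,z$ in which $D$ is given by $xy=z=0$, and write $\Omega=h\,dx\wedge dy\wedge dz$. We may take $\lambda=dz$. A section $\nu$ of $N_\phi$ is locally given by its values $P,Q\in\widehat\cO_D$ on the equations $xy,z$. On the two branches it induces the meromorphic normal fields
\[
(P/x)\,\partial_y+Q\,\partial_z\qquad\text{and}\qquad (P/y)\,\partial_x+Q\,\partial_z .
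\]

For $\nu'\in T$, the expression $\Omega(-,\nu,\nu')$ is a meromorphic $1$-form on $\coprod C_i$. Its residues at the two points over our node add up to $h(0)P(0)\mu(\nu')$. The sum over all nodes vanishes for every $\nu'$, so independence forces $P(0)=0$ at every node. The formulae above identify the sections with this property with the elements of $T$ killed by all the incidence forms.
\end{proof}

\subsection{Linear sections}

By a \emph{linear section} we mean a curve $C=X_a\cap X_b$, for transversal $a,b\in V$. Its normal bundle is $\mathrm{Hom}(\langle a,b\rangle,H|_C)$. We write $\nu(s)\in\H^0(C,H)$ for the value of a normal field $\nu$ on $s\in\langle a,b\rangle$.

\begin{proposition}\label{curverigid}
If $k$ is minimal for $X$, then every finite set $F_0\subset V$ of smooth forms lies in a finite set $F\subset V$ of smooth forms with the following property. Let $\cC$ be the set of linear sections defined by pairs from $F$. Then the common kernel in $\bigoplus_{C\in\cC}\H^0(C,N_C)$ of the incidence forms of all crossings is $\H^0(X,T_X)$.
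\end{proposition}
\begin{proof}
Call a curve $E\subset X_s$ a \emph{cross} if it is the union of two linear sections meeting transversally in $X_s$. Given a smooth $s\in V$ and four linear sections in $X_s$, a general pair $w,w'\in V$ cuts out a cross in $X_s$ whose intersection with each of the four is finite and reduced. This condition is open in $s$ and the four curves, and these vary in a Noetherian parameter space. So there is a finite set $W$ of smooth forms from which $w,w'$ can always be chosen. Apply Proposition \ref{rigid} to $F_0\cup W$ to obtain $F$.

Take $(\nu_C)$ in the common kernel, and fix $s\in F$. If $C,C'\in\cC$ meet transversally at $x$ inside $X_s$, their incidence condition says that $\nu_C(s)(x)=\nu_{C'}(s)(x)$. For a cross $E\subset X_s$ with components in $\cC$, the two sections therefore glue to an element
\[
\delta_E\in\H^0(E,H)\cong\H^0(X_s,H).
\]
If $C\in\cC$ lies in $X_s$ and $C\cap E$ is finite and reduced, then $\delta_E|_C=\nu_C(s)$, because the difference has at least $2\deg H|_C$ zeros. Any two crosses can be compared with a third cut out by $W$, so $\delta(s):=\delta_E$ is independent of $E$. By the choice of $W$ again, $\delta(s)|_C=\nu_C(s)$ for every $C\in\cC$ contained in $X_s$.

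The deformation $\delta$ satisfies (P), since $\nu_C(s)$ is linear in $s$. For a star $s_0,\dots,s_3$ at $x$, the curves $X_{s_0}\cap X_{s_1}$ and $X_{s_2}\cap X_{s_3}$ have a crossing at $x$, and its incidence condition is (S). Thus $\delta$ comes from a vector field, and hence so does $(\nu_C)$. The field is unique by \eqref{HL}.
\end{proof}

A single point of a linear section may take part in many crossings. The next lemma lets us separate them.

\begin{lemma}\label{cover}
A linear section $C$ has \'etale covers $\tilde C\to C$ of arbitrarily large degree with $\H^0(\tilde C,N_{\tilde C})=\H^0(C,N_C)$.
\end{lemma}
\begin{proof}
We have $K_C=H^2|_C$, so $H|_C$ has degree $g-1$, where $g\geq2$ is the genus. Thus
\[
\Theta:=\{\eta\in\Pic^0(C):\H^0(C,H\ten\eta)\ne0\}
\]
is a divisor. It contains $O(q^{2g-2})$ points of order $q$. Indeed, for a flat metric on $\Pic^0(C)(\Cx)$, these points are the centres of disjoint balls of radius $c/q$. By Lelong's inequality, $\Theta$ has volume at least $c'q^{2-2g}$ in each ball.

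For a prime $q$, there are more than $q^{2g-1}$ subgroups of order $q$. When $q$ is large, one of them therefore meets $\Theta$ only in $0$. If $\eta$ generates this subgroup, the associated cover has
\[
\H^0(\tilde C,N_{\tilde C})=\bigoplus_{i=0}^{q-1}\H^0(C,H\ten\eta^i)^{\oplus2}=\H^0(C,N_C).\qedhere
\]
\end{proof}

\subsection{Semiregular representatives}

\begin{theorem}\label{repthm}
If $k$ is minimal for $X$, then for every $z\in\CH_1(X)$ there is a semiregular unramified morphism $\phi\colon D\to X$ from a nodal curve, with $\phi_*[D]=z+mH^2$ for some $m\in\Z$. If $\H^1(X,\cO_X)=0$, then $\H^0(D,N_\phi)=\H^1(D,N_\phi)=0$.

For $k=\Cx$, the same statements hold modulo algebraic equivalence.
\end{theorem}
\begin{proof}
By Hironaka's smoothing theorem \cite{Hir}, the group of one-cycles on a smooth projective threefold is generated by smooth curves modulo rational equivalence. A smooth curve $Z$ lies on a smooth surface in $|aH|$ for $a\gg0$. A general member of $|bH-Z|$ on that surface, for $b\gg0$, is a smooth curve of class $abH^2-[Z]$. We may thus assume that $z=\sum[Z_i]$ with each $Z_i$ smooth.

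On each $Z_i$, choose finitely many distinct points $p$ and linear sections $C_p$ crossing $Z_i$ at $p$, such that a section of $N_{Z_i}$ lying in the image of $T_pC_p$ for every $p$ must vanish. This is possible because each new general choice can be made to exclude a given non-zero section. Apply Proposition \ref{curverigid} to smooth forms defining the $C_p$, obtaining a set $\cC$.

Consider the chosen crossings together with all crossings in $\cC$. The common kernel of their incidence forms on
\[
T=\bigoplus_i\H^0(Z_i,N_{Z_i})\oplus\bigoplus_{C\in\cC}\H^0(C,N_C)
\]
is $\H^0(X,T_X)$. Discard crossings until the forms are linearly independent, keeping the same kernel.

Replace each $C\in\cC$ by a cover from Lemma \ref{cover} whose degree exceeds the number of crossings. We can then lift the crossings so that no point is used twice. This changes neither $T$ nor the incidence forms. Gluing gives $\phi\colon D\to X$, of class $z+mH^2$, and Lemma \ref{nodal} gives $\H^0(D,N_\phi)=\H^0(X,T_X)$. Thus $\phi$ is semiregular. The vanishing statement follows from \eqref{HL} and the duality $\H^1(D,N_\phi)\cong\H^0(D,N_\phi)^\vee$.

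For $k=\Cx$, choose a minimal field of definition by Lemma \ref{minlemma}. Every cycle and every very ample bundle is algebraically equivalent to one of the same kind over that field, so the first case applies.
\end{proof}

\subsection{Deformations}

Take a smooth projective morphism $f\colon\cX\to S$ of smooth complex varieties, with fibre $X_\Cx$ at $s$. Bloch's theorem is stated for embeddings, so we include a proof of the version we need. It follows \cite{Blo} and Ran's method of lifting tangent vectors \cite{Ran}.

\begin{lemma}\label{deflemma}
If $\phi\colon D\to X_\Cx$ is semiregular and the class $\gamma$ of $\phi_*[D]$ stays Hodge near $s$, then $\phi$ extends to a family of maps from nodal curves over an \'etale neighbourhood of $s$.
\end{lemma}
\begin{proof}
Let $(U,u)$ be an affine \'etale chart at $\phi$ for the stack of stable maps to the fibres of $f$, with disconnected curves allowed. After shrinking $U$, the universal map $\phi_U\colon D_U\to\cX_U$ is unramified, with normal bundle $N$.

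Every $2$-form on $X_\Cx$ extends to a local section $\omega$ of $f_*\Omega^2_{\cX/S}$. By semiregularity, all sections of $N^\vee\ten\omega_{D_U/U}$ on the fibre at $u$ therefore extend. Cohomology and base change then shows that, near $u$, the module $\H^1(D_U,N)$ is locally free and its dual is generated by such forms $\omega$.

Take a vector field $\theta$ on $S$, with Kodaira--Spencer class $\kappa(\theta)$. The obstruction to lifting $\theta$ to $U$ is the image of $\kappa(\theta)$ in $\H^1(D_U,N)$. Up to sign, its pairing with $\omega$ is the trace of $\phi_U^*(\kappa(\theta)\lrcorner\,\omega)$.

We compute this trace over an Artinian quotient $A$ of $\cO_{U,u}$. The relative de Rham cohomology of $\cX_A$ is $\H^*(X_\Cx,A)$, and pullback to $D_A$ followed by the trace is pairing with $\gamma$. Moreover, $\kappa(\theta)\lrcorner\,\omega$ is the graded part of the Gauss--Manin derivative $\nabla_\theta\omega\in F^1$. The trace is thus the image in $A$ of
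\[
\langle\gamma,\nabla_\theta\omega\rangle=\theta\langle\gamma,\omega\rangle .
\]
This vanishes, because $\langle\gamma,\omega\rangle=0$ wherever $\gamma$ is Hodge.

So for \'etale coordinates $t_1,\dots,t_r$ centred at $s$, the fields $\partial/\partial t_i$ lift to derivations $\theta_i$ near $u$. The ring homomorphism
\[
g\mapsto\sum_{a_1,\dots,a_r}\frac{t_1^{a_1}\cdots t_r^{a_r}}{a_1!\cdots a_r!}\,(\theta_1^{a_1}\cdots\theta_r^{a_r}g)(u)
\]
is a formal section of $U\to S$ through $u$. Artin approximation \cite{Art} now gives a section through $u$ over an \'etale neighbourhood of $s$.
\end{proof}

We can choose $H$ over $k$ algebraically equivalent to the restriction of a relatively ample bundle on $\cX$. Since $\Pic^0_{\cX/S}$ is smooth, $H$ then extends over an \'etale neighbourhood of $s$. Combining Theorem \ref{repthm} with Lemma \ref{deflemma}, and subtracting $mH^2$, gives the following:

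\begin{corollary}\label{defcor}
Take $z\in\CH_1(X)$ whose cohomology class stays Hodge near $s$. If $k$ is minimal for $X$, then $z_\Cx$ is the restriction of a class in $\CH^2(\cX_{S'})$, for some \'etale neighbourhood $S'$ of $s$. If $k=\Cx$, the same holds modulo algebraic equivalence.

In particular, for $S$ a smooth connected curve, the specialisation map from the Griffiths group of the geometric generic fibre to that of $X_\Cx$ is surjective.
\end{corollary}

When $\H^1(X,\cO_X)=0$, the condition on the cohomology class is automatic.

\begin{remark}\label{sharprk}
Over $\Cx$, algebraic equivalence cannot be replaced by rational equivalence. Suppose that the algebraic part of the intermediate Jacobian is non-zero for $X$ but zero for the very general fibre, as for the Fermat quintic. Then only countably many normal functions come from cycles, whereas $X_\Cx$ has uncountably many Abel--Jacobi values.

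Some hypothesis on $K_X$ is also needed. For suitable $d$, Koll\'ar showed that all curves on a very general hypersurface of degree $d$ in $\mathbb P^4$ have degree divisible by a fixed prime \cite{Kol}. A line on the Fermat hypersurface of that degree therefore does not extend, even modulo homological equivalence.
\end{remark}

\section{The Abel--Jacobi map for curves on surfaces}\label{surfsn}

From now on $n=2$, so $X$ is a K3 or abelian surface. Let $\omega$ be a symplectic form on $X$.

\subsection{Higher cycles on smooth curves}

Let $M$ be the cokernel of the tame symbol $K_2(k(X))\to\bigoplus_Ck(C)^\times$, where $C$ runs over integral curves. Then $\CH^2(X,1)$ is the kernel of the divisor map from $M$ to zero-cycles. For a divisor $E$ and a function $g$ invertible at its generic points, write $(E,g)$ for the resulting element of $M$. We have
\begin{equation}\label{tame}
(\dv f,g)=(\dv g,f)
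\end{equation}
whenever $\dv f$ and $\dv g$ have no common component.

\begin{lemma}\label{smoothgen}
The group $M$ is generated by the elements $(X_a,g)$ with $a$ a smooth form.
\end{lemma}
\begin{proof}
Work modulo the subgroup generated by these elements. Take any form $a$, and a function $c$ which is a ratio of products of smooth forms coprime to $a$. For a general form $a'$ of the same degree as $a$, equation \eqref{tame} gives $(X_a,c)=(\dv c,a/a')=0$.

For coprime forms $a,b$, we can therefore define $e(a,b):=(X_a,b/b')$, where $b'$ is any smooth form of the same degree as $b$ and coprime to $a$. This is additive in $b$, symmetric by \eqref{tame}, and zero if $b$ is smooth. It depends only on $b$ modulo $a$.

These elements generate the quotient. Indeed, any integral curve $C$ is a component of $X_a$ for some reduced $a$, and any non-zero function on $C$ is the restriction of a ratio of forms which equals $1$ on the other components. So it suffices to show that $e(a,b)=0$ for $a$ reduced. We argue by induction on the total length $l(a,b)$ of $X_a\cap X_b$ at the points where both curves are singular.

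First replace $b$ by $bw+ua$, where $w$ is a general form of large degree and $u$ is general. This changes neither $e$ nor $l$. By Bertini, the new curve $X_b$ is smooth away from the points counted by $l$. In particular it is reduced, and we are done if $l=0$.

Otherwise, take a point $x$ counted by $l$. Choose a smooth form $y$, coprime to $ab$, which vanishes at $x$ and at no other singular point of $X_a$ or $X_b$. By symmetry, we may assume that $a$ divides $b$ in the local ring of $X_y$ at $x$. Choose a smooth form $v$ of large degree which vanishes on the scheme $(X_a\cap X_y)\setminus\{x\}$ and at no singular point of $X_a$. Then $vb$ vanishes on $X_a\cap X_y$, so $vb=u'a+yb''$ for some $u',b''$. Thus $e(a,b)=e(a,b'')$.

At $x$, the ideal $(a,b'')$ has smaller colength than $(a,b)$. At the other singular points of $X_a$, the two ideals agree. Hence $l(a,b'')<l(a,b)$.
\end{proof}

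\subsection{The Abel--Jacobi map}

Take $f\colon\cX\to S$ smooth and projective over a smooth complex variety, with fibre $X_\Cx$ at $s$. As before, we may assume that $H$ extends to $\cX$.

Let $\cC$ be a finite set of curves on $X$ defined by smooth forms. Let $B$ be the fibre product over $S$ of the relative Hilbert schemes of these curves, with base point $b$. Near $b$, each factor is a projective bundle over a translate of $\Pic^0_{\cX/S}$. So $B$ is smooth over $S$ at $b$, with relative tangent space the complexification of
\[
T:=\bigoplus_{C\in\cC}\H^0(C,N_C)\cong\bigoplus_{C\in\cC}\H^0(C,K_C).
\]
The isomorphism here is given by $\omega$. The product $J\to B$ of the relative Jacobians has Lie algebra $T_\Cx^\vee$ at $b$. Let $J'$ be the kernel of the sum map from $J$ to the relative Albanese variety of $\cX$. It is smooth, and its Lie algebra at $b$ is the annihilator of $\H^0(X,T_X)\subset T$.

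\begin{definition}
A \emph{node} is a triple $(C,C',x)$, where $C,C'\in\cC$ meet transversally at $x$. Its \emph{boundary} consists of the divisor $x$ on $C$ and the divisor $-x$ on $C'$. For an integral combination $u$ of nodes, write $\partial_Cu$ for its boundary on $C$.

Nodes extend uniquely to sections over an \'etale neighbourhood of $b$. If every $\partial_Cu$ has degree zero, the extended boundaries define a section $\AJ_u$ of $J'$ over that neighbourhood. If every $\partial_Cu$ is principal, then $\AJ_u$ vanishes at $b$. We then write $Q_u\colon T_\Cx\to T_\Cx^\vee$ for its derivative along the fibre of $B$ over $s$.
\end{definition}

\begin{definition}
A \emph{triple point} consists of curves $C_1,C_2,C_3\in\cC$ which are pairwise transversal at a point $x$. Choose non-zero $t_i\in T_xC_i$ with $t_1+t_2+t_3=0$. The \emph{concurrency form} on $T$ is
\[
\mu(\nu):=\sum_i\omega(t_i,\nu_{C_i}(x)).
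\]
The associated \emph{triangle} is $(C_1,C_2,x)+(C_2,C_3,x)+(C_3,C_1,x)$.
\end{definition}

A triangle has boundary zero. The form $\mu$ vanishes on $\nu$ precisely when the three normal vectors $\nu_{C_i}(x)$ come from a single tangent vector.

\begin{lemma}\label{triangle}
For a triangle $u$, the map $Q_u$ is a non-zero multiple of $\nu\mapsto\mu(\nu)\mu$.
\end{lemma}
\begin{proof}
Take indices modulo $3$. The number $w:=\omega(t_i,t_{i+1})$ is non-zero and independent of $i$. Put $a_i=\omega(t_i,\nu_{C_i}(x))$, and let $v_i$ be the velocity of the node $(C_i,C_{i+1},x)$. Then $\omega(t_i,v_i)=a_i$ and $\omega(t_{i+1},v_i)=a_{i+1}$.

Thus $v_i-v_{i-1}=\tau_it_i$ for some $\tau_i$. Pairing with $t_{i+1}=-t_i-t_{i-1}$ gives
\[
-w\tau_i=a_{i+1}+a_i+a_{i-1}=\mu(\nu).
\]
The derivative of the boundary class on $C_i$ is the functional $\alpha\mapsto\tau_i\alpha(t_i)$ on $\H^0(C_i,K_{C_i})$. Summing over $i$ gives $-w^{-1}\mu(\nu)\mu$.
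\end{proof}

\subsection{Deformations of higher cycles}

\begin{corollary}\label{k1cor}
If $k$ is minimal for $X$, then every $\alpha\in\CH^2(X,1)$ extends to $\CH^2(\cX_{S'},1)$ for some \'etale neighbourhood $S'$ of $s$.
\end{corollary}
\begin{proof}
By Lemma \ref{smoothgen}, we have $\alpha=\sum(C,g_C)$ for distinct curves $C$ defined by smooth forms. Through each zero or pole $x$ of these functions, choose a smooth hyperplane section $E_x$ transversal at $x$ to all the curves $C$ containing $x$. Put
\[
u=\sum_{C,x}\mathrm{ord}_x(g_C)\,(C,E_x,x).
\]
We set $g_C=1$ on every curve which we add. Since $\sum\dv g_C=0$, we then have $\partial_Cu=\dv g_C$ for all $C$.

On each curve $C$ chosen so far, take finitely many points at which no non-zero section of $N_C$ vanishes simultaneously. Add two smooth hyperplane sections through each of these points to make it a triple point. Apply Proposition \ref{rigid} to all the hyperplane sections now present, and let $\cC$ be the resulting set of curves. On a surface, both (P) and (S) are concurrency conditions. So the common kernel of the concurrency forms on $T$ is $\H^0(X,T_X)$.

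Choose triple points whose forms are a basis for the annihilator of $\H^0(X,T_X)$, and let $h$ be the sum of their triangles. By Lemma \ref{triangle}, $Q_h$ maps onto the Lie algebra of $J'$. Hence so does $Q_{u+mh}=Q_u+mQ_h$ for all but finitely many integers $m$. For such $m$, the zero scheme of $\AJ_{u+mh}$ is smooth over $S$ at $b$. It therefore has a section through $b$ over an \'etale neighbourhood $S'$.

After shrinking $S'$, we obtain smooth relative curves $\tilde C\subset\cX_{S'}$, with functions $\tilde g_C$ whose divisors are the extended boundaries of $u+mh$. These divisors add up to zero on $\cX_{S'}$, so $\sum(\tilde C,\tilde g_C)$ defines a class in $\CH^2(\cX_{S'},1)$. Since $h$ has boundary zero, $\tilde g_C|_C$ has the same divisor as $g_C$. Rescaling each $\tilde g_C$ by a constant makes the class restrict to $\alpha$.
\end{proof}

\begin{remark}
Corollary \ref{k1cor} applies to a decomposable class $(E,a)$ with $a\in\Qb^\times$ even when the divisor $E$ does not deform. It fails for transcendental $a$.

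To see this, suppose that the family and the point $s$ are defined over $\Qb$, and take a derivation $\partial$ of $\Cx$ with $\partial a\neq0$. It lifts to $\cX_{S'}$. An extension of $(E,a)$ would have a class in $\H^1(\cX_{S'},\Omega^2_{\cX_{S'}/\Q})$. Contracting with $\partial$ would lift $(\partial a/a)\,c_1(E)$ to $\H^1(\cX_{S'},\Omega^1_{\cX_{S'}/\Cx})$. This is impossible unless $c_1(E)$ stays of type $(1,1)$ to first order.
\end{remark}

\end{document}
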